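\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\p{{\overline p}}
\def\crH{\mathscr H}\def\gH{\mathfrak H}
\def\gX{\mathfrak X}\def\gF{\mathfrak F}
\def\cA{\mathcal A}\def\eps{\varepsilon}
\DeclareMathOperator{\Str}{Str}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tors}{Tors}\DeclareMathOperator{\tor}{tor}
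\DeclareMathOperator{\Reg}{Reg}

\title[A Cheeger--M\"uller theorem in intersection homology]
{A Cheeger--M\"uller theorem in intersection homology, in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55N33, 58J52, 57Q10, 57N80}
\keywords{Intersection homology; blown-up cohomology; analytic torsion; Reidemeister torsion}

\begin{document}

\begin{abstract}
We compare analytic torsion and intersection R-torsion on a compact triangulated pseudomanifold of arbitrary depth. Their logarithms differ by a sum of terms, each given by a model space built from the star of one simplex. In particular, the two torsions have the same ratio for two flat unitary bundles of the same rank. For finite coverings, this expresses the alternating product of the orders of torsion of integral intersection homology in spectral terms.

The result holds for every perversity and every measurable metric quasi-isometric to a piecewise flat one. It needs no Witt condition and no hypothesis on the cohomology or the spectrum of the links.
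\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Poincar\'e duality was extended to pseudomanifolds in two ways: by M.~Goresky and R.~MacPherson with intersection chains (\cite{GM1}, \cite{GM2}), and by J.~Cheeger with square integrable forms (\cite{Ch80}, \cite{Ch83}). The two theories agree over the reals. Over the integers, the torsion of the links obstructs the duality of the intersection pairing (\cite{GS}). D.~Chataur, M.~Saralegi-Aranguren and D.~Tanr\'e showed in \cite{CST} that a duality by cap product nevertheless holds over any ring, between their blown-up cohomology and intersection homology. There is thus a good integral theory, whose torsion subgroups are invisible to harmonic forms.

On a manifold, analysis recovers part of this information from the non-zero spectrum. This is the conjecture of Ray and Singer (\cite{RS}), proved by Cheeger (\cite{Ch79}) and W.~M\"uller (\cite{Mu}): analytic torsion equals Reidemeister torsion. The corresponding question for pseudomanifolds goes back to A.~Dar (\cite{Dar}), who introduced the intersection R-torsion.

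The known answers concern singularities of depth one. For isolated conical singularities, U.~Ludwig (\cite{Lu}) proved a comparison theorem in which each singular point contributes the torsion of a model operator on a cone; see also \cite{Le} and \cite{HS}. For one smooth singular stratum, analytic torsion was studied by R.~Mazzeo and B.~Vertman (\cite{MV}), and P.~Albin, F.~Rochon and D.~Sher (\cite{ARS}) obtained a comparison theorem under conditions on the dimensions and on the links. Apart from orbifolds (\cite{SY}), we know of no such theorem in greater depth.

In this work, we treat all depths and all perversities. Let $X$ be a compact triangulated pseudomanifold, with a measurable metric quasi-isometric to a piecewise flat one. To a perversity $\p$ corresponds a weighted complex of square integrable forms which computes the blown-up cohomology $\crH^*_\p$. No weight is needed for the upper middle perversity. We write $T$ for the analytic torsion of this complex and $\tau$ for the intersection R-torsion (Definitions~\ref{def:tau} and~\ref{def:T}). For a simplex $\sigma$, let $M_\sigma$ be the closed pseudomanifold made of $2^{\dim\sigma+1}$ mirror copies of the star of $\sigma$.

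\begin{mainthm}
\begin{enumerate}
\item If $E$ and $F$ are flat unitary bundles of the same rank on $X$, then
\[
\frac{T(X;E)}{T(X;F)}=\frac{\tau(X;E)}{\tau(X;F)}.
\]
\item If $E$ is any flat unitary bundle on the regular part of $X$, then
\[
\log\frac{T(X;E)}{\tau(X;E)}
=\sum_{\sigma\ne\emptyset}\frac{(-1)^{\dim\sigma}}{2^{\dim\sigma+1}}\,
\log\frac{T(M_\sigma;E)}{\tau(M_\sigma;E)}.
\]
\end{enumerate}
\end{mainthm}

For a measurable metric, a single zeta function need not be defined at the origin. In each formula, the analytic torsions are to be gathered on one side, and we prove that the resulting combination of zeta functions is entire. When the separate torsions exist, the formulas hold as written. This is the case for unweighted piecewise flat Witt spaces, by the heat expansion of \cite{Ch83}.

Both statements come from Theorem~\ref{thm:main}: the two torsions agree on any formal combination of pseudomanifolds in which the vertex stars cancel. With the duality of \cite{CST}, it gives a spectral formula for the torsion of integral intersection homology in finite coverings (Corollary~\ref{cor:integral}). For cubical metrics, the local terms depend only on the links of the vertices (Corollary~\ref{cor:cubes}).

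The proof constructs no heat kernel near the singular set. We give the \v Cech differential of a cover by stars a coefficient $s$, and let $s$ vary from $0$ to $\infty$. At $s=0$ we find the quotient of the two torsions. For large $s$ the spectrum goes to infinity. The variation in between is local, because waves propagate at a speed which does not depend on $s$. Deformations which connect a complex to a direct sum were used for gluing formulas by S.~Vishik (\cite{Vi}) and M.~Lesch (\cite{Le}), and mapping cones were used by Burghelea, Friedlander and Kappeler (\cite{BFK}). The variation formula is that of \cite{RS}, and the use of finite propagation follows \cite{CGT}. We borrow the word ``balanced'' from A.~Gaifullin's work on links (\cite{Ga}), and the reflection construction from M.~Davis (\cite{Da}).

Let us also say what is not done. We do not evaluate the model terms in closed form, except in the case of Corollary~\ref{cor:cubes} where they vanish. Thus we do not recover the finer information on isolated cones contained in \cite{Lu} and \cite{HS}. Our R-torsion is defined from a Mayer--Vietoris spectral sequence, whereas Dar works with simplicial intersection chains.

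\medskip
Section~\ref{sec:back} contains the topological definitions. In Section~\ref{sec:L2}, we study the weighted complexes and prove that their eigenvalues grow polynomially. The deformation occupies Section~\ref{sec:def}. Theorems~\ref{thm:main} and~\ref{thm:local}, which contain the Main Theorem, are proved in Section~\ref{sec:main}.

\medskip
Throughout, $\dim\emptyset=-1$. On a graded space, $N$ is multiplication by the degree and $\Str(\cdot)=\Tr((-1)^N\,\cdot)$. The letters $C$ and $c$ denote positive constants which depend only on the spaces, metrics and bundles under consideration. We write $a\asymp b$ if $C^{-1}a\le b\le Ca$.

\section{Background on intersection cohomology and torsion}\label{sec:back}

We fix the notation and define the topological side of the comparison.

\subsection{Pseudomanifolds}

A \emph{pseudomanifold} of dimension $n\ge1$ is here a finite simplicial complex $X$ in which every simplex lies in an $n$-simplex, and every $(n-1)$-simplex lies in exactly two. The \emph{regular part} $X^\circ$ is the complement of the $(n-2)$-skeleton. For $U\subset X$, we set $U^\circ=U\cap X^\circ$. The singular strata are the open simplices of codimension at least $2$. The link $L_\sigma$ of such a simplex is a pseudomanifold of dimension $\codim\sigma-1$.

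Let $x_v$ be the barycentric coordinate of the vertex $v$, and let $\eta=1/(2n+2)$. We set
\[
U_\sigma=\{x\in X\mid x_v>\eta\text{ for all }v\in\sigma\},\qquad U_\emptyset=X.
\]
The sets $U_v$ form an open cover with nerve $X$. The functions
\[
\varphi_v=\frac{(x_v-\tfrac32\eta)_+}{\sum_u(x_u-\tfrac32\eta)_+}
\]
are a Lipschitz partition of unity subordinate to it.

\subsection{Intersection cohomology}

A \emph{perversity} $\p$ assigns an integer to each simplex of codimension at least $2$. Let $E$ be a local system on $X^\circ$. The \emph{Deligne sheaf} of $(\p,E)$ is characterized, up to a unique isomorphism in the derived category, by two properties (cf.~\cite{GM2}).
\begin{enumerate}
\item[(i)] Its restriction to $X^\circ$ is $E$.
\item[(ii)] At a point of a singular stratum $\sigma$, its stalk cohomology is zero in degrees $>\p(\sigma)$. In degrees $\le\p(\sigma)$, it maps isomorphically to the hypercohomology of a small conical neighborhood with $\sigma$ removed.
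\end{enumerate}
We denote its hypercohomology on an open set $U$ by $\crH^*_\p(U;E)$. Then $\crH^k_\p(U_\sigma;E)$ is $\crH^k_\p(L_\sigma;E)$ for $k\le\p(\sigma)$, and is zero otherwise.

For constant coefficients, $\crH^*_\p$ is the blown-up cohomology (\cite{CST2}). If $X$ is oriented, the cap product with the fundamental class is an isomorphism
\begin{equation}\label{eq:PD}
\crH^k_\p(X;\Z)\cong\gH^\p_{n-k}(X;\Z)
\end{equation}
onto tame intersection homology (\cite[Theorem B]{CST}). For a perversity of Goresky and MacPherson, the right side is their intersection homology, which does not depend on the triangulation.

\subsection{Determinant lines}\label{subsec:det}

For a finite dimensional graded vector space $V$, set $\det V=\bigotimes_k(\det V^k)^{(-1)^k}$. A differential on $V$ gives an isomorphism $\det V\cong\det H(V)$, whose sign will play no role. We use the following standard facts (\cite{Mi}, \cite{Fr}).

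If $V$ is filtered, this isomorphism is the composite of those given by the successive pages of the spectral sequence.

If $V$ is acyclic and has an inner product, let $\tor(V)$ be the norm of the element of $\det V$ which corresponds to $1$. With $\Delta=dd^*+d^*d$, we have
\begin{equation}\label{eq:tor}
2\log\tor(V)=\Str(N\log\Delta).
\end{equation}
An isomorphism of complexes $f\colon V\to V'$ gives
\[
\tor(V')=\tor(V)\prod_k|\det f^k|^{(-1)^k},
\]
the determinants being taken in orthonormal bases.

Let $G$ be a finitely generated graded abelian group. The \emph{integral metric} on $\det(G\otimes\C)$ gives the norm $\prod_k|\Tors G^k|^{(-1)^k}$ to the element defined by bases of $G/\Tors G$. If $G$ is a complex, then $\det(G\otimes\C)\cong\det(H(G)\otimes\C)$ is an isometry for the integral metrics.

\subsection{Intersection R-torsion}

From now on, $E$ is a flat unitary bundle on $X^\circ$. For each $\sigma\neq\emptyset$, we choose a metric $\nu_\sigma$ on $\det\crH^*_\p(U_\sigma;E)$.

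Suppose first that $E$ is trivial on $U_\sigma^\circ$, as always happens if $E$ extends to $X$. A flat orthonormal frame identifies $\crH^*_\p(U_\sigma;E)$ with a sum of copies of $\crH^*_\p(U_\sigma;\Z)\otimes\C$. We take the integral metric, which is independent of the frame.

In the other cases, we use the $L^2$ metric on the harmonic forms of the link $L_\sigma$, for the standard metric and weight of Section~\ref{sec:L2}. The only property needed in the proofs is that $\nu_\sigma$ is preserved by isomorphisms of the data over the open star of $\sigma$.

The spectral sequence of the augmented \v Cech complex of the cover $(U_v)$ has $E_1=\bigoplus_\sigma\crH^*_\p(U_\sigma;E)$, where $\sigma=\emptyset$ is included. It converges to zero, and so defines an element
\begin{equation}\label{eq:MV}
\mathbf 1\in\bigotimes_\sigma\big(\det\crH^*_\p(U_\sigma;E)\big)^{(-1)^{\dim\sigma}}.
\end{equation}

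\begin{definition}\label{def:tau}
The \emph{intersection R-metric} is the metric $\nu_\emptyset$ on $\det\crH^*_\p(X;E)$ for which $\mathbf 1$ has norm one. If $|\cdot|$ is the metric on this line given by $L^2$ harmonic forms, the \emph{intersection R-torsion} is $\tau=\nu_\emptyset/|\cdot|$.
\end{definition}

When $\crH^*_\p(X;E)=0$, the number $\tau$ does not involve the Riemannian metric. For a manifold with a flat unitary bundle and a perversity of Goresky and MacPherson, the $E_1$ page is the augmented simplicial cochain complex, and $\tau$ is the Reidemeister torsion.

For $E=\C$, the spectral sequence is defined over $\Z$. By \S\ref{subsec:det}, $\nu_\emptyset$ is then the integral metric of $\crH^*_\p(X;\Z)$. Hence
\begin{equation}\label{eq:integral}
\tau(X;\C)=\prod_k\left(\frac{|\Tors\crH^k_\p(X;\Z)|}{\Reg_k(X)}\right)^{(-1)^k},
\end{equation}
where $\Reg_k(X)$ is the covolume of the integral classes in the real harmonic $k$-forms.

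\section{Square integrable forms on a pseudomanifold}\label{sec:L2}

In this section, we attach a Hilbert complex to each perversity. The cone computation is Cheeger's (\cite{Ch80}), and the realization of other perversities by a change of norm goes back to M.~Nagase (\cite{Na}). We give the proofs because we need eigenvalue bounds with weights and twisted coefficients.

\subsection{Summable complexes}

A \emph{Hilbert complex} (\cite{BL}) is a finite sequence of Hilbert spaces with closed, densely defined operators $d$ such that $d^2=0$. The operator $D=d+d^*$ is self-adjoint, and we set $\Delta=D^2$. A \emph{homotopy} is a bounded operator of degree $-1$ which preserves $\Dom d$.

The complex is \emph{summable} if $D$ has discrete spectrum and, for some $\alpha$, has at most $C(1+\lambda)^\alpha$ eigenvalues in $[-\lambda,\lambda]$. In this case, $P$ denotes the projection on $\ker\Delta$ and $K=d^*\Delta^{-1}(1-P)$ is the Green operator. They satisfy $dK+Kd=1-P$.

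\begin{lemma}\label{lem:criterion}
A Hilbert complex is summable if, and only if, there is a homotopy $h$ with $dh+hd=1-S$, where $h$ and $S$ belong to a Schatten class. In particular, summability is preserved by a change to equivalent inner products.
\end{lemma}

\begin{proof}
If the complex is summable, take $h=K$ and $S=P$. Conversely, for $u\in\Dom D$ we have
\begin{equation}\label{eq:basic}
\|u\|^2\le\|hu\|\,\|d^*u\|+\|h^*u\|\,\|du\|+\|Su\|\,\|u\|.
\end{equation}
Let $\lambda\ge1$. For some $\alpha$, there is a subspace of codimension at most $C\lambda^\alpha$ on which $h$ and $h^*$ have norm at most $1/(4\lambda)$ and $S$ has norm at most $1/4$. By \eqref{eq:basic}, it meets the spectral subspace of $D$ for $[-\lambda,\lambda]$ only in $0$.
\end{proof}

\subsection{Metrics and weights}

Let $g_0$ be the flat metric on $X^\circ$ for which the simplices are equilateral with unit edges. Let $A$ be a real function on the simplices of codimension at least $2$. Consider the chamber $x_{v_0}\ge\dots\ge x_{v_n}$ of an $n$-simplex. On it, we set
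\[
\sigma_i=[v_0,\dots,v_i],\qquad r_i=x_{v_{i+1}}/x_{v_i},\qquad w_A=\prod_{i=0}^{n-2}r_i^{A(\sigma_i)}.
\]
Up to bounded factors, the $r_i$ are the radial coordinates of the blow-up $\mathtt c\Delta_0\times\dots\times\mathtt c\Delta_{n-1}\times\Delta_n$ of the chamber used in \cite{CST}. The function $A$ induces one on each link, by $\rho\mapsto A(\sigma\cup\rho)$.

\begin{definition}\label{def:weighted}
A \emph{weighted pseudomanifold} $\gX=(X,A,g,w,E)$ consists of $X$, $A$ and $E$ as above, a measurable Riemannian metric $g\asymp g_0$, and a measurable function $w\asymp w_A$. Its \emph{perversity} is given by
\[
\p(\sigma)=\text{the largest integer}<\tfrac12\big(\codim\sigma+A(\sigma)\big).
\]
\end{definition}

Every perversity occurs, with $A=2\p+2-\codim$. The choice $A=0$, $w=1$ gives the upper middle perversity.

For an open set $U\subset X$, let $\Omega(U)$ be the space of $E$-valued forms $\omega$ on $U^\circ$ with $\int|\omega|_g^2\,w\,d\mathrm{vol}_g<\infty$. We give $d$ its maximal domain: $\omega\in\Dom d$ if the distribution $d\omega$ lies in $\Omega(U)$. Lipschitz functions preserve $\Dom d$, hence also $\Dom d^*$. Bi-Lipschitz homeomorphisms which respect the bundles, and the weights up to bounded factors, induce bounded isomorphisms of these complexes.

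\begin{remark}\label{rem:capacity}
A closed polyhedral subset of codimension at least $2$ in a manifold has zero capacity, and so carries no non-zero distribution of class $H^{-1}$. For $w=1$, removing it does not change the complex. Through smooth triangulations, Definition~\ref{def:weighted} therefore includes closed Riemannian manifolds and spaces with isolated conical singularities, with their usual maximal complexes.
\end{remark}

\subsection{Cylinders and cones}

\begin{lemma}\label{lem:cone}
Let $M$ be a manifold of dimension $\ell$ with a metric $g_M$, a weight $w_M$ and a flat unitary bundle. Suppose that its maximal complex $\Omega(M)$ is summable.
\begin{enumerate}
\item[(a)] The complex of the cylinder $(0,1)\times M$ is summable, and pull-back from $M$ is an isomorphism in cohomology.
\item[(b)] Give $(0,1)\times M$ the metric $dr^2+r^2g_M$ and the weight $r^aw_M$. Then its complex is summable. In degrees $k<(\ell+1+a)/2$, pull-back from $M$ is an isomorphism in cohomology. In the other degrees, the cohomology is zero.
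\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of the maximal domain, test forms are a core for $d^*$ on $M$. The eigenforms of $\Delta$ span another core. So an equation $d\omega=\theta$ on $(0,1)\times M$ holds if, and only if, it holds when tested against the forms $f(r)\psi$ and $f(r)\,dr\wedge\psi$, with $f\in C_c^\infty(0,1)$ and $\psi$ an eigenform. Both complexes are therefore Hilbert sums of subcomplexes indexed by the eigenvalues of $M$.

(a) Each summand is the tensor product of a finite dimensional complex with the maximal complex of the interval. The eigenvalues of the Laplacians add, and the assertion follows.

(b) $\bullet$ \emph{The harmonic part.} A harmonic $k$-form on $M$ contributes the complex $f\mapsto f'$ on $L^2(r^\beta dr)$, with $\beta=\ell-2k+a$. If $\beta>-1$, constants are square integrable. Then $u\mapsto-\int_r^1u$, followed by the projection orthogonal to the constants, is a homotopy from the identity to the projection on the constants. If $\beta\le-1$, then $u\mapsto\int_0^ru$ is a contraction. In both cases the operator is Hilbert--Schmidt, since
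\[
\iint_{r<\rho}(r/\rho)^\beta\,dr\,d\rho<\infty\ \ (\beta>-1),\qquad
\iint_{\rho<r}(r/\rho)^\beta\,dr\,d\rho<\infty\ \ (\beta<1).
\]
This part has the announced cohomology.

$\bullet$ \emph{The remaining part.} The Green operator of $M$ gives a contraction $h_0(\omega_1+dr\wedge\omega_2)=K\omega_1-dr\wedge K\omega_2$. It lowers the degree along $M$, so its norm on the slice at $r$ is at most $Cr$.

Fix $\lambda\ge2$. Let $\psi(r)$ be equal to $1$ for $r\le1/\lambda$, to $0$ for $r\ge2/\lambda$, and affine in between. The chain map
\[
R=1-(d\,\psi h_0+\psi h_0\,d)=1-\psi-d\psi\wedge h_0
\]
is bounded uniformly in $\lambda$. It factors through the restriction to $\{r>1/(2\lambda)\}$. On this region, the norms agree with those of a cylinder up to factors $C\lambda^{C}$. By (a), our part has there a contraction $h_1$ with Schatten norm at most $C\lambda^{C}$, for a fixed exponent.

Thus $h=\psi h_0+Rh_1$ is a contraction on the cone, and it lies within $C/\lambda$ of an operator of rank at most $C\lambda^{C}$. The compression of a contraction to a map $\ker d\to(\ker d)^\perp$ is again a contraction, and it does not depend on the one chosen. Letting $\lambda$ vary, we see that the singular values of this compression decay polynomially. Lemma~\ref{lem:criterion} applies.
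\end{proof}

\subsection{The de Rham theorem}

\begin{proposition}\label{prop:deRham}
For every weighted pseudomanifold and every $\sigma$, including $\sigma=\emptyset$, the complex $\Omega(U_\sigma)$ is summable. Its cohomology is $\crH^*_\p(U_\sigma;E)$, and the spectral sequence of the augmented \v Cech complex $\bigoplus_\sigma\Omega(U_\sigma)$ is the one used in \eqref{eq:MV}.
\end{proposition}

\begin{proof}
We may take $g=g_0$ and $w=w_A$, and we use induction on $n$. If $\codim\sigma\le1$, then $U_\sigma^\circ$ is bi-Lipschitz to a cube on which $w\asymp1$, and Lemma~\ref{lem:cone}(a) applies.

Let $\sigma\ne\emptyset$ have dimension $j\le n-2$. A point of $U_\sigma$ is written $\sum_{v\in\sigma}x_vv+ry$ with $y\in L_\sigma$. The coordinates $((x_v),r)$ range over a $(j+1)$-simplex of which $\{r=0\}$ is a facet. Choose a PL homeomorphism from this simplex to $[0,1]^j\times[0,1]$ which sends that facet onto $[0,1]^j\times\{0\}$. It changes $r$ by a bounded factor. So $U_\sigma^\circ$ is bi-Lipschitz to the product of $(0,1)^j$ with the metric cone on $L_\sigma^\circ$.

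We claim that $w_A\asymp r^{A(\sigma)}w_A(y)$ on $U_\sigma$. In a given chamber, let $v_m$ be the last vertex which belongs to $\sigma$. Then $r_i\ge\eta$ for $i<m$. If $\sigma_m=\sigma$, then $r_m\asymp r$, and the later ratios are those of $y$. Otherwise $r\ge\eta$; the ratios $r_i$ with $i\ge m$ are comparable to the last ratios of $y$, and the other ratios of $y$ are at least $\eta$. This proves the claim.

By induction and Lemma~\ref{lem:cone}, $\Omega(U_\sigma)$ is summable. Its cohomology is that of $\Omega(L_\sigma)$ truncated above $\p(\sigma)$, and is represented by pull-backs from the link.

Now choose $h_v$ and $S_v$ on each $U_v$ as in Lemma~\ref{lem:criterion}, and set $h\omega=\sum_v\varphi_vh_v(\omega|_{U_v})$. Then
\[
dh+hd=1-\sum_v\varphi_vS_v+\sum_vd\varphi_v\wedge h_v,
\]
so $\Omega(X)$ is summable.

Finally, consider the sheaf on $X$ of forms $\omega$ such that $\omega$ and $d\omega$ are square integrable near each point. It is fine. The above computation, applied to small conical neighborhoods, shows that it satisfies (i) and (ii), so it is the Deligne sheaf. The inclusion of $\Dom d\subset\Omega(U_\sigma)$ in its sections over $U_\sigma$ is an equality for $\sigma=\emptyset$. For $\sigma\ne\emptyset$ it is a quasi-isomorphism, since the same pull-backs represent the cohomology of both sides. These inclusions commute with restrictions, which gives the last assertion.
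\end{proof}

\section{Analytic torsion and the \v Cech deformation}\label{sec:def}

We define the analytic side of the comparison and establish the three properties of the deformation, together with the cancellation of heat traces.

\subsection{Definitions}

A \emph{family} is a finite formal combination $\gF=\sum_ic_i\gX_i$ of weighted pseudomanifolds of the same dimension, with real coefficients. We set $\log\tau(\gF)=\sum_ic_i\log\tau(\gX_i)$.

\begin{definition}\label{def:T}
For $\operatorname{Re}z$ large, let $\zeta_\gF(z)=\sum_ic_i\Str\big(N\Delta_i^{-z}(1-P_i)\big)$, where $\Delta_i$ is the Laplacian of $\Omega(X_i)$. If $\zeta_\gF$ has a meromorphic continuation which is regular at $0$, the \emph{analytic torsion} of $\gF$ is given by $\log T(\gF)=-\frac12\zeta'_\gF(0)$.
\end{definition}

The families for which $T$ is defined form a vector space, on which $\log T$ is linear.

Two vertices $v\in X_i$ and $v'\in X_j$ have the \emph{same type} if there is a simplicial isomorphism of their closed stars which sends $v$ to $v'$ and which, over the open stars, preserves $A$, $g$, $w$ and lifts to an isomorphism of the flat unitary bundles.

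\begin{definition}
The family $\gF$ is \emph{balanced} if, for each type, $\sum_ic_in_i=0$, where $n_i$ is the number of vertices of $X_i$ of that type.
\end{definition}

Let $f(\sigma)$ be a number which depends only on the data over the open star of $\sigma\ne\emptyset$. Sharing $f(\sigma)$ equally among the vertices of $\sigma$, we see that a balanced family satisfies
\begin{equation}\label{eq:cancel}
\sum_ic_i\sum_{\emptyset\ne\sigma\in X_i}f(\sigma)=0.
\end{equation}

We also need a truncated torsion. For $\eps>0$, set
\[
\ell_\eps(\mu)=-\int_\eps^\infty e^{-t\mu}\,\frac{dt}t\quad(\mu>0),\qquad\ell_\eps(0)=\log\eps+\gamma,
\]
where $\gamma$ is Euler's constant. Then $\mu\,\ell_\eps'(\mu)=e^{-\eps\mu}$, and $\ell_\eps(\mu)-\log\mu$ tends to $\ell_\eps(0)$ as $\mu\to0$. We define $T_\eps(U_\sigma)$ by
\[
2\log T_\eps(U_\sigma)=\Str\big(N\ell_\eps(\Delta)\big)\quad\text{on }\Omega(U_\sigma).
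\]
We also set $\tau_\sigma=\nu_\sigma/|\cdot|$, where $|\cdot|$ is the metric given by the harmonic forms of $\Omega(U_\sigma)$. Thus $\tau_\emptyset=\tau(\gX)$.

\subsection{The deformation}

Fix a weighted pseudomanifold. Let
\[
\cA=\bigoplus_\sigma\Omega(U_\sigma)
\]
be the Hilbert space of alternating \v Cech cochains, the empty simplex included. Let $J$ be multiplication by $\dim\sigma$. We grade $\cA$ by the total degree $N$, the sum of $J$ and the degree of forms.

The \v Cech differential $\delta$ is bounded and anticommutes with $d_0=(-1)^Jd$. For $s\ge0$, the operator
\[
d_s=d_0+s\delta
\]
makes $\cA$ a Hilbert complex. We have $D_s=D_0+sB$, with $B=\delta+\delta^*$ bounded. By Proposition~\ref{prop:deRham} and the min-max principle, there is an $\alpha$ such that
\begin{equation}\label{eq:count}
\#\{\text{eigenvalues of }D_s\text{ in }[-\lambda,\lambda]\}\le C(1+\lambda+s)^\alpha .
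\end{equation}

\begin{lemma}\label{lem:gap}
For $s>0$, the complex $(\cA,d_s)$ is acyclic. For $s\ge1$, we have $|D_s|\ge cs$.
\end{lemma}

\begin{proof}
Set $(\kappa\omega)_{v_0\dots v_k}=\sum_v\varphi_v\,\omega_{vv_0\dots v_k}$. This is a homotopy with $\delta\kappa+\kappa\delta=1$. The operator $Q=d_0\kappa+\kappa d_0$ is given by exterior products with the $d\varphi_v$, so it is bounded. It lowers $J$, so it is nilpotent. As $d_s\kappa+\kappa d_s=s+Q$ commutes with $d_s$, the operator $\kappa(s+Q)^{-1}$ is a contraction of $d_s$. Its norm is at most $C/s$ for $s\ge1$, and we conclude with \eqref{eq:basic}.
\end{proof}

Let $\chi_\sigma$ be the Euler characteristic of $\Omega(U_\sigma)$. Acyclicity gives $\sum_\sigma(-1)^{\dim\sigma}\chi_\sigma=0$. Therefore
\begin{equation}\label{eq:e}
e:=\Str(J|_{\ker\Delta_0})=\sum_{\sigma\ne\emptyset}(-1)^{\dim\sigma}(\dim\sigma+1)\chi_\sigma .
\end{equation}

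\begin{proposition}\label{prop:deformation}
For $s>0$ and $0<\eps\le1$, let $\Phi(\eps,s)=\Str\big(N\ell_\eps(\Delta_s)\big)$. Then
\begin{enumerate}
\item[(a)] $s\,\partial_s\Phi(\eps,s)=2\Str\big(Je^{-\eps\Delta_s}\big)$;
\item[(b)] $|\Phi(\eps,1/\eps)|\le Ce^{-c/\eps}$;
\item[(c)] $\displaystyle\lim_{s\to0}\big(\Phi(\eps,s)-2e\log s\big)
=e\,\ell_\eps(0)+2\sum_\sigma(-1)^{\dim\sigma}\log\frac{T_\eps(U_\sigma)}{\tau_\sigma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) In each degree, $\Delta_s$ is associated with the form $\|d_su\|^2+\|d_s^*u\|^2$. This form is polynomial in $s$ and has a constant domain. The eigenvalues and eigenvectors can therefore be chosen analytic in $s$ (\cite[VII.4]{Ka}). We have $|\partial_s\mu|\le C\sqrt\mu$ for each eigenvalue $\mu$, and the spectrum stays away from $0$ locally in $s>0$. With \eqref{eq:count}, this allows us to differentiate $\Phi$ term by term.

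We have $s\,\partial_sd_s=[J,d_s]$ and $s\,\partial_sd_s^*=-[J,d_s^*]$. For a unit eigenvector $u$, writing $d=d_s$, we get
\[
\tfrac12s\,\partial_s\mu=\langle Jdu,du\rangle-\langle Jd^*u,d^*u\rangle
+\operatorname{Re}\langle Ju,(dd^*-d^*d)u\rangle .
\]
Fix $s$ and an eigenvalue $\mu$. Let $a_k$ and $b_k$ be the traces of the compressions of $J$ to the coexact and exact parts of its eigenspace in degree $k$. Since $\mu^{-1/2}d$ maps the coexact part in degree $k$ isometrically onto the exact part in degree $k+1$, the sum of the $s\,\partial_s\mu$ over this eigenspace is
\[
2\mu\,(b_{k+1}-a_{k-1}+b_k-a_k).
\]
Multiplying by $(-1)^kk$ and summing over $k$ gives $2\mu\sum_k(-1)^k(a_k+b_k)$. As $\mu\,\ell'_\eps(\mu)=e^{-\eps\mu}$, we obtain (a).

(b) By Lemma~\ref{lem:gap}, the eigenvalues $\lambda$ of $|D_{1/\eps}|$ satisfy $\lambda\ge c/\eps$. Hence $|\ell_\eps(\lambda^2)|\le Ce^{-\eps\lambda^2}\le Ce^{-c\lambda}$. Summing with \eqref{eq:count} gives (b).

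(c) Let $H=\ker\Delta_0$, and choose $\Lambda>0$ below the positive spectrum of $\Delta_0$. For small $s$, the spectral projection $\Pi_s$ of $\Delta_s$ on $[0,\Lambda]$ is a chain map, and it tends in norm to the projection $P$ on $H$. Its image $V_s$ is a finite dimensional acyclic complex whose eigenvalues tend to $0$. By \eqref{eq:tor}, the behavior of $\ell_\eps$ at $0$ and dominated convergence,
\begin{equation}\label{eq:split}
\Phi(\eps,s)=2\log\tor(V_s)+\Str\big(N\ell_\eps(\Delta_0)\big)+o(1).
\end{equation}
On each $\Omega(U_\sigma)$, the non-zero eigenvalues cancel in $\Str\ell_\eps(\Delta)$. Separating $J$ from the degree of forms, we find
\begin{equation}\label{eq:zero}
\Str\big(N\ell_\eps(\Delta_0)\big)=e\,\ell_\eps(0)+2\sum_\sigma(-1)^{\dim\sigma}\log T_\eps(U_\sigma).
\end{equation}

It remains to determine $\tor(V_s)$. Let $K$ be the Green operator of $d_0$, and define on $H$
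\[
\iota_s=\sum_{j\ge0}(-sK\delta)^j,\qquad d^H_s=sP\delta\,\iota_s .
\]
The sum is finite because $\delta$ raises $J$. By the homological perturbation lemma (\cite{Cr}), $d^H_s$ is a differential and $\iota_s\colon(H,d^H_s)\to(\cA,d_s)$ is a chain map. The chain map $\Pi_s\iota_s\colon H\to V_s$ tends to the identity of $H$. It is thus an isomorphism for small $s$, and its determinants tend to $1$ in modulus. Moreover $d^H_s=s^Jd^H_1s^{-J}$. By \S\ref{subsec:det},
\begin{equation}\label{eq:small}
\log\tor(V_s)=\log\tor(H,d^H_1)+e\log s+o(1).
\end{equation}

The map $\iota_1$ respects the filtration by $J$ and induces the identity of $H$ on the $E_1$ pages. By Proposition~\ref{prop:deRham}, $\tor(H,d^H_1)$ is therefore the $L^2$ norm of the element $\mathbf 1$ of \eqref{eq:MV}. This element has norm one for the metrics $\nu_\sigma$, so
\[
\log\tor(H,d^H_1)=-\sum_\sigma(-1)^{\dim\sigma}\log\tau_\sigma .
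\]
Together with \eqref{eq:split}, \eqref{eq:zero} and \eqref{eq:small}, this gives (c).
\end{proof}

\subsection{Cancellation of heat traces}

\begin{proposition}\label{prop:heat}
Let $\sum_ic_i\gX_i$ be balanced, and let $G$ be a fixed function of the operators $J$ and $N$. Then, for all $s\ge0$ and $0<t\le1$,
\[
\Big|\sum_ic_i\Tr\big(Ge^{-t\Delta_{i,s}}\big)\Big|\le C(1+s)^\alpha e^{-c/t}.
\]
\end{proposition}

\begin{proof}
$\bullet$ \emph{The speed of propagation does not depend on $s$.} Multiplication by $x_v$ commutes with $B$. For real $z$, we thus have
\[
e^{zx_v}D_se^{-zx_v}=D_s-z[D_0,x_v],
\]
and the commutator is bounded. It follows that $\|e^{zx_v}e^{i\xi D_s}e^{-zx_v}\|\le e^{C|z\xi|}$. Letting $z\to-\infty$, we see that $e^{i\xi D_s}$ sends elements supported in $\{x_v\ge\eta\}$ to elements supported in $\{x_v\ge\eta-C|\xi|\}$. Choose $\xi_0>0$ with $C\xi_0\le\eta/2$ for all the $\gX_i$.

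$\bullet$ \emph{Waves depend only on the type.} Let $v$ and $v'$ have the same type. The isomorphism of stars identifies the subspaces $\cA_v$ and $\cA_{v'}$ of elements supported in the open stars, and it respects $G$, $B$ and $\varphi_v$. On elements supported in $\{x_v\ge\eta/2\}$, it respects $\Dom d_0$ and $d_0$. It also respects $\Dom d_0^*$ and $d_0^*$ there, as one sees by multiplying the elements of $\Dom d_0$ by a cutoff function of $x_v$.

By uniqueness for the equation $\partial_\xi u=iD_su$, the operators $e^{i\xi D_s}\varphi_v$ and $e^{i\xi D'_s}\varphi_{v'}$ correspond to each other for $|\xi|\le\xi_0$. They preserve $\cA_v$ and $\cA_{v'}$ and vanish on the orthogonal complements.

Let $f$ be a Schwartz function whose Fourier transform is supported in $[-\xi_0,\xi_0]$. Then $f(D_s)$ is of trace class by \eqref{eq:count}, and $\Tr(Gf(D_s)\varphi_v)$ depends only on the type of $v$. As $\sum_v\varphi_v=1$ and the family is balanced,
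\[
\sum_ic_i\Tr\big(Gf(D_{i,s})\big)=0.
\]

$\bullet$ \emph{The remainder.} Multiply the Fourier transform of $e^{-t\lambda^2}$ by a smooth cutoff, supported in $[-\xi_0,\xi_0]$ and equal to $1$ near $0$. This gives $e^{-t\lambda^2}=f_t(\lambda)+\rho_t(\lambda)$, with $f_t$ as above and
\[
|\rho_t(\lambda)|\le Ce^{-c/t}(1+|\lambda|)^{-\alpha-2}.
\]
By \eqref{eq:count}, the trace norm of $\rho_t(D_{i,s})$ is at most $C(1+s)^\alpha e^{-c/t}$.
\end{proof}

\section{Comparison of the two torsions. Theorems~\ref{thm:main} and~\ref{thm:local}}\label{sec:main}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\gF$ be a balanced family of weighted pseudomanifolds. Then $\zeta_\gF$ is entire and
\[
T(\gF)=\tau(\gF).
\]
\end{theorem}

The difference of two bundles on the same space gives the first part of the Main Theorem.

\begin{corollary}\label{cor:ratio}
Fix $(X,A,g,w)$. Let $E$ and $F$ be flat unitary bundles on $X^\circ$ which are isomorphic over the open star of each vertex, for instance two flat unitary bundles of the same rank on $X$. Then
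\[
\frac{T(X;E)}{T(X;F)}=\frac{\tau(X;E)}{\tau(X;F)}.
\]
If $\crH^*_\p(X;E)$ and $\crH^*_\p(X;F)$ vanish, the left side does not depend on $g$ or $w$.
\end{corollary}

If $\widetilde X\to X$ is a covering of degree $m$, with the lifted data, then $\widetilde X-mX$ is balanced. From \eqref{eq:PD} and \eqref{eq:integral}, we deduce the next formula.

\begin{corollary}\label{cor:integral}
Let $X$ be oriented, let $E=\C$, and let $\widetilde X\to X$ be a covering of degree $m$. Then
\[
\log T(\widetilde X-mX)=\sum_k(-1)^k\left(
\log\frac{|\Tors\gH^\p_{n-k}(\widetilde X;\Z)|}{\Reg_k(\widetilde X)}
-m\log\frac{|\Tors\gH^\p_{n-k}(X;\Z)|}{\Reg_k(X)}\right).
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\gF=\sum_ic_i\gX_i$.

$\bullet$ \emph{The zeta function.} Let $\theta(t)=\sum_ic_i\Str(Ne^{-t\Delta_i})$, computed on the complexes $\Omega(X_i)$, and let $b=\lim_{t\to\infty}\theta(t)$. Apply Proposition~\ref{prop:heat} with $s=0$ and a function $G$ supported on $J=-1$. It gives $\theta(t)=O(e^{-c/t})$ as $t\to0$. The formula
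\[
\Gamma(z)\,\zeta_\gF(z)=\int_0^1t^{z-1}\theta(t)\,dt-\frac bz+\int_1^\infty t^{z-1}(\theta(t)-b)\,dt
\]
shows that $\zeta_\gF$ is entire. Since $1/\Gamma(z)=z+\gamma z^2+O(z^3)$, it also gives
\begin{equation}\label{eq:limit}
-\zeta'_\gF(0)=\gamma b-\int_0^1\theta\,\frac{dt}t-\int_1^\infty(\theta-b)\,\frac{dt}t
=\lim_{\eps\to0}\,2\sum_ic_i\log T_\eps(X_i).
\end{equation}

$\bullet$ \emph{The value at $s=0$.} Set $\Theta(\eps,s)=\sum_ic_i\Phi_i(\eps,s)$. By \eqref{eq:cancel} and \eqref{eq:e}, we have $\sum_ic_ie_i=0$. By \eqref{eq:cancel} again, the terms with $\sigma\ne\emptyset$ in Proposition~\ref{prop:deformation}(c) cancel. Therefore
\begin{equation}\label{eq:start}
\lim_{s\to0}\Theta(\eps,s)=-2\sum_ic_i\log\frac{T_\eps(X_i)}{\tau(\gX_i)}.
\end{equation}

$\bullet$ \emph{The variation.} By Proposition~\ref{prop:deformation}(a), $s\,\partial_s\Theta=2\Psi$, where
\[
\Psi(\eps,s)=\sum_ic_i\Str\big(Je^{-\eps\Delta_{i,s}}\big).
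\]
Proposition~\ref{prop:heat} gives
\begin{equation}\label{eq:first}
|\Psi(\eps,s)|\le C(1+s)^\alpha e^{-c/\eps}.
\end{equation}
We need a second estimate near $s=0$. There, the non-zero eigenvalues cancel in each summand of $\cA$, so $\Psi(\eps,0)=\sum_ic_ie_i=0$.

For one of the $\gX_i$, let $W_s=e^{-\eps\Delta_s/2}$. From $\|e^{i\xi D_s}-e^{i\xi D_0}\|\le s|\xi|\,\|B\|$ and the Fourier inversion formula, we get $\|W_s-W_0\|\le Cs$. For $s\le1$, the trace norm of $W_s$ is at most $C\eps^{-\alpha/2}$, by \eqref{eq:count}. Writing $W_s^2-W_0^2=(W_s-W_0)W_s+W_0(W_s-W_0)$, we obtain
\begin{equation}\label{eq:second}
|\Psi(\eps,s)|\le Cs\,\eps^{-\alpha/2}\qquad(s\le1).
\end{equation}
On $(0,1]$ we use the geometric mean of \eqref{eq:first} and \eqref{eq:second}, and on $[1,1/\eps]$ we use \eqref{eq:first}. This gives
\[
\int_0^{1/\eps}|\partial_s\Theta(\eps,s)|\,ds
\le C\eps^{-\alpha/4}e^{-c/(2\eps)}+C\eps^{-\alpha-1}e^{-c/\eps}.
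\]

$\bullet$ \emph{Conclusion.} The last bound tends to $0$ with $\eps$. So does $\Theta(\eps,1/\eps)$, by Proposition~\ref{prop:deformation}(b). Hence the right side of \eqref{eq:start} tends to $0$, and \eqref{eq:limit} gives $T(\gF)=\tau(\gF)$.
\end{proof}

\subsection{The local formula}

Let $\gX$ be a weighted pseudomanifold and let $\sigma\ne\emptyset$ be a simplex. Let $S_\sigma$ be the join of the two-point sets $\{v^+,v^-\}$, for $v\in\sigma$. It is a sphere of dimension $\dim\sigma$. We set
\[
M_\sigma=S_\sigma*L_\sigma .
\]
This is a pseudomanifold of dimension $n$. The map $v^\pm\mapsto v$ folds it onto the closed star $\sigma*L_\sigma$, and is an isomorphism on each simplex. Pulling back $A$, $g$, $w$ and $E$ gives a weighted pseudomanifold $\gX_\sigma$, which depends only on the data over the closed star of $\sigma$.

\begin{theorem}\label{thm:local}
The family
\[
\gF=\gX-\sum_{\sigma\ne\emptyset}\frac{(-1)^{\dim\sigma}}{2^{\dim\sigma+1}}\,\gX_\sigma
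\]
is balanced. Hence $T(\gF)=\tau(\gF)$, which is the second part of the Main Theorem.
\end{theorem}

\begin{proof}
For $v\in\sigma$, let $Y(\sigma,v)$ be the cone $v*S_{\sigma\setminus v}*L_\sigma$, with the data pulled back by the folding map. In $M_\sigma$, the star of each of the vertices $v^\pm$ is $Y(\sigma,v)$, and the star of a vertex $u$ of $L_\sigma$ is $Y(\sigma\cup u,u)$.

Let $j=\dim\sigma$. In the sum over the simplices, $Y(\sigma,v)$ occurs twice in $M_\sigma$, for a total coefficient $(-1)^j2^{-j}$. If $j\ge1$, it also occurs once in $M_{\sigma\setminus v}$, with the coefficient $(-1)^{j-1}2^{-j}$, and the two contributions cancel. If $j=0$, the total is $1$, and $Y(v,v)$ is the star of $v$ in $X$.
\end{proof}

For cubical metrics, there are simpler models. Let $L$ be a simplicial complex with $m(L)$ vertices. Let $R_L\subset[0,1]^{m(L)}$ be the union of the faces whose free coordinates form a simplex of $L$, possibly empty. In the next statement, cubical complexes are triangulated by barycentric subdivision. They carry the Euclidean metric of their unit cubes, with $A=0$ and $w=1$. Every pseudomanifold has such a cubical subdivision.

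\begin{corollary}\label{cor:cubes}
Let $X$ be a cubical pseudomanifold with vertex links $L_v$, and let $E$ be a flat unitary bundle of rank $q$ on $X$. Then, with the analytic torsions gathered on one side,
\[
\log\frac{T(X;E)}{\tau(X;E)}=q\sum_v2^{-m(L_v)}\log\frac{T(R_{L_v};\C)}{\tau(R_{L_v};\C)}.
\]
The term of $v$ is defined and equal to zero if $L_v$ is a simplicial suspension. If this holds for every $v$, then $T(X;E)$ is defined and equals $\tau(X;E)$.
\end{corollary}

\begin{proof}
The type of the barycenter of a $j$-cube depends only on $j$ and on the link of that cube. At each of its $2^j$ vertices $v$, the cube determines a set of $j$ free coordinates. The complex $R_{L_v}$ has $2^{m(L_v)-j}$ cubes with these free coordinates, all with the same link as the given cube. So $(X,E)-\sum_v2^{-m(L_v)}(R_{L_v},\C^q)$ is balanced, and the formula follows.

If $L=S^0*L'$, then $R_L=S\times Y$, where $S$ is a circle of length $4$ and $Y=R_{L'}$. By Remark~\ref{rem:capacity}, the complex of $R_L$ is the tensor product of those of $S$ and $Y$. Let $\chi$ be the Euler characteristic of $\Omega(Y)$. The zeta function of $R_L$ is $\chi$ times that of $S$, so $T(R_L;\C)=4^{-\chi}$. On the other side,
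\[
\crH^k_\p(R_L;\Z)=\crH^k_\p(Y;\Z)\oplus\crH^{k-1}_\p(Y;\Z).
\]
In \eqref{eq:integral}, the torsion subgroups and the covolumes of $Y$ cancel. The generators of $H^0(S;\Z)$ and $H^1(S;\Z)$ have norms $2$ and $1/2$, and we are left with $\tau(R_L;\C)=4^{-\chi}$.
\end{proof}

\begin{example}
We end with a space which is not a Witt space, and on which analytic torsion distinguishes the perversities.

Let $f=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on the torus $\mathbb T^2$ and on its suspension $Y$. Let $X$ be the mapping torus of $f\colon Y\to Y$, triangulated so that two fibers are subcomplexes. Let $E_\vartheta$ be the flat line bundle pulled back from the circle, with holonomy $z=e^{i\vartheta}\ne1$.

Cut $X$ along the two fibers. The bundle is trivial on both pieces, so their R-metrics and those of the fibers are the integral ones. These cancel in the Mayer--Vietoris sequence, and we get
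\[
\tau(X;E_\vartheta)=\prod_k\big|\det\big(1-zf^*\mid\crH^k_\p(Y;\C)\big)\big|^{(-1)^{k+1}},
\]
all the determinants being non-zero. The contributions of degrees $0$ and $3$ cancel. The group $H^1(\mathbb T^2)$ appears in degree $1$ for the upper middle perversity, and in degree $2$ for the zero perversity.

For every measurable metric $g\asymp g_0$, Corollary~\ref{cor:ratio} thus gives, for the unweighted Laplacian,
\[
\frac{T(X;E_\vartheta)}{T(X;E_{\vartheta'})}=\frac{3-2\cos\vartheta}{3-2\cos\vartheta'}.
\]
With the weight $A=2-\codim$, which corresponds to the zero perversity, the ratio is the inverse of this number.
\end{example}

\begin{thebibliography}{99}

\bibitem{ARS} P.~Albin, F.~Rochon and D.~Sher, \emph{A Cheeger--M\"uller theorem for manifolds with wedge singularities}, Anal. PDE \textbf{15} (2022), 567--642.

\bibitem{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

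\bibitem{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Relative torsion}, Commun. Contemp. Math. \textbf{3} (2001), 15--85.

\bibitem{CST} D.~Chataur, M.~Saralegi-Aranguren and D.~Tanr\'e, \emph{Poincar\'e duality with cap products in intersection homology}, Adv. Math. \textbf{326} (2018), 314--351.

\bibitem{CST2} D.~Chataur, M.~Saralegi-Aranguren and D.~Tanr\'e, \emph{Blown-up intersection cochains and Deligne's sheaves}, Geom. Dedicata \textbf{204} (2020), 315--337.

\bibitem{Ch79} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. \textbf{109} (1979), 259--322.

\bibitem{Ch80} J.~Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. \textbf{36}, Amer. Math. Soc., 1980, 91--146.

\bibitem{Ch83} J.~Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. \textbf{18} (1983), 575--657.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

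\bibitem{Cr} M.~Crainic, \emph{On the perturbation lemma, and deformations}, arXiv:math/0403266.

\bibitem{Dar} A.~Dar, \emph{Intersection R-torsion and analytic torsion for pseudomanifolds}, Math. Z. \textbf{194} (1987), 193--216.

\bibitem{Da} M.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

\bibitem{Fr} D.~Freed, \emph{Reidemeister torsion, spectral sequences, and Brieskorn spheres}, J. Reine Angew. Math. \textbf{429} (1992), 75--89.

\bibitem{Ga} A.~Gaifullin, \emph{Construction of combinatorial manifolds with the prescribed sets of links of vertices}, arXiv:0801.4741.

\bibitem{GM1} M.~Goresky and R.~MacPherson, \emph{Intersection homology theory}, Topology \textbf{19} (1980), 135--162.

\bibitem{GM2} M.~Goresky and R.~MacPherson, \emph{Intersection homology II}, Invent. Math. \textbf{72} (1983), 77--129.

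\bibitem{GS} M.~Goresky and P.~Siegel, \emph{Linking pairings on singular spaces}, Comment. Math. Helv. \textbf{58} (1983), 96--110.

\bibitem{HS} L.~Hartmann and M.~Spreafico, \emph{Intersection torsion and analytic torsion of spaces with conical singularities}, preprint, 2020.

\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, second ed., Springer, 1976.

\bibitem{Le} M.~Lesch, \emph{A gluing formula for the analytic torsion on singular spaces}, Anal. PDE \textbf{6} (2013), 221--256.

\bibitem{Lu} U.~Ludwig, \emph{An extension of a theorem by Cheeger and M\"uller to spaces with isolated conical singularities}, Duke Math. J. \textbf{169} (2020), 2501--2570.

\bibitem{MV} R.~Mazzeo and B.~Vertman, \emph{Analytic torsion on manifolds with edges}, Adv. Math. \textbf{231} (2012), 1000--1040.

\bibitem{Mi} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966), 358--426.

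\bibitem{Mu} W.~M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem{Na} M.~Nagase, \emph{$L^2$-cohomology and intersection homology of stratified spaces}, Duke Math. J. \textbf{50} (1983), 329--368.

\bibitem{RS} D.~B.~Ray and I.~M.~Singer, \emph{R-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. \textbf{7} (1971), 145--210.

\bibitem{SY} S.~Shen and J.~Yu, \emph{Flat vector bundles and analytic torsion on orbifolds}, Comm. Anal. Geom. \textbf{30} (2022), 575--656.

\bibitem{Vi} S.~Vishik, \emph{Generalized Ray--Singer conjecture. I. A manifold with a smooth boundary}, Comm. Math. Phys. \textbf{167} (1995), 1--102.

\end{thebibliography}

\end{document}
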